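\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\Bad}{\mathbf{Bad}}
\newcommand{\SL}{\mathrm{SL}}
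\newcommand{\diag}{\mathrm{diag}}

\begin{document}

\title[Host's theorem in the space of lattices]{Positive Entropy for One Weight Forces Equidistribution for All Other Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be an ergodic measure of positive entropy for a weighted diagonal flow on $\SL_3(\RR)/\SL_3(\ZZ)$. We prove that $\mu$-almost every lattice equidistributes under the flows of all other weights. This is the analogue of Host's theorem in the space of lattices, and a pointwise strengthening of the Einsiedler--Katok--Lindenstrauss theorem in dimension three.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Approximation with two different weights}
Let $G=\SL_3(\RR)$ and $\Gamma=\SL_3(\ZZ)$, and let $X=G/\Gamma$ be the space of unimodular lattices in $\RR^3$, with its Haar probability measure $m_X$. A \textsl{weight} is a pair $\bw=(w_1,w_2)$ of positive numbers with sum $1$. It defines the flow
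$$g^{\bw}_t=\diag(e^{w_1t},e^{w_2t},e^{-t}).$$
We call $x\in X$ \textsl{$\bw$-badly approximable} if $\{g_t^{\bw}x:t\geq0\}$ is bounded, and \textsl{$\bw$-generic} if this trajectory equidistributes with respect to $m_X$. For the lattice $\{(q\alpha+p_1,q\beta+p_2,q):p_1,p_2,q\in\ZZ\}$, the first property says that $(\alpha,\beta)$ belongs to the classical set $\Bad(\bw;1)$.

How does the behavior of a lattice for one weight constrain its behavior for another? Schmidt raised this problem because Littlewood's conjecture would follow if two of the sets $\Bad(\bw;1)$ were disjoint. They never are \cite{BPV}. Moreover, the $\bw$-badly approximable lattices form a hyperplane absolute winning set \cite{AGK}, and Wu has recently proved the same for weighted matrices of any size \cite{Wu26a} and for all $\mathrm{Ad}$-diagonalizable flows \cite{Wu26b}. So there is no constraint at the level of Hausdorff dimension.

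The same is true of multiplication by $2$ and by $3$ on the circle, where the points with both orbits non-dense form a winning set. There the constraint appears at the level of measures. Host's theorem \cite{Ho95,HS15} states that almost every point of an ergodic $\times3$-invariant measure of positive entropy equidistributes under $\times2$. It contains Rudolph's theorem \cite{Ru90} on jointly invariant measures. The counterpart of Rudolph's theorem on $X$ is due to Einsiedler, Katok and Lindenstrauss \cite{EKL}. This suggests the following question.

\begin{question}\label{Q:Host}
Let $\mu$ be an ergodic measure of positive entropy for the flow $g^{\bw}_t$, and let $\bw'\neq\bw$. Is $\mu$-almost every lattice $\bw'$-generic?
\end{question}

Results on dense orbits for a commuting flow were obtained in \cite{BET,KW}. We do not know of an earlier answer to Question \ref{Q:Host}. This paper answers it affirmatively, for all $\bw'$ at once.

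\begin{theorem}\label{T:main}
Let $\mu$ be an ergodic $g_t^{\bw}$-invariant probability measure on $X$ with positive entropy. Then $\mu$-almost every lattice is $\bw'$-generic for every weight $\bw'\neq\bw$.
\end{theorem}

The theorem applies in particular to compactly supported measures, whose typical lattices are $\bw$-badly approximable. Such a lattice is badly approximable for no other weight. Thus the winning intersections above are null for every invariant ergodic measure of positive entropy.

\subsection{Relationship to measure rigidity}
Let $\fa=\{\bff\in\RR^3:f_1+f_2+f_3=0\}$, and write $e^{\bff}=\diag(e^{f_1},e^{f_2},e^{f_3})$. Theorem \ref{T:main} is a special case of the following statement.

\begin{theorem}\label{T:dyn}
Let $\ba\in\fa$ have no zero entry, and let $\mu$ be an ergodic $e^{\ba}$-invariant probability measure on $X$ with positive entropy. Then $\mu$-almost every $x$ has the following property. For every $\bb\in\fa\smallsetminus\RR\ba$ with no zero entry,
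$$\lim_{T\to\infty}\frac1T\int_0^T\phi(e^{t\bb}x)\,dt=\int_X\phi\,dm_X\qquad\text{for all }\phi\in C_c(X).$$
\end{theorem}

\begin{corollary}\label{C:rigid}
Let $\ba,\bb,\mu$ be as in Theorem \ref{T:dyn}. If $\mu\neq m_X$, then $\mu$ is singular to every probability measure invariant under the flow $e^{t\bb}$.
\end{corollary}

Corollary \ref{C:rigid} contains the three-dimensional case of the theorem of \cite{EKL}, in which a single measure is assumed invariant under both directions. Our proof does not use that theorem.

Positive entropy is necessary, as compact orbits of the diagonal group show. So is the condition on $\ba$: for $\ba=(1,0,-1)$, the measure may live on lattices containing $\be_2$. The condition on $\bb$ removes three lines from $\fa$, and we do not know whether it is needed. Our results concern dimension three and typical lattices. They do not settle Littlewood's conjecture, for which the zero entropy case is the remaining obstacle; see \cite{WW} for the present state of the related conjectures.

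\subsection{Organization of the paper and strategy of the proof}
Section \ref{S:pre} collects facts on entropy and leafwise measures. It also shows that the future of a typical point can rarely be forecast from its past (Lemma \ref{L:forecast}).

Section \ref{S:nondeg} contains the arithmetic input. It shows that unstable conditional measures of positive entropy move in both indecomposable root directions. Otherwise a coordinate plane would be determined by the past, and also by two independent futures. Since past and future are nearly independent, this plane would have a zero-dimensional distribution, and Liouville's inequality rules that out. The near independence is an entropy form of the asymptotic product structure in \cite{BPS}.

In Section \ref{S:nondiv}, we exclude escape of mass. As in \cite{Wu26a}, we follow a short vector along an auxiliary diagonal direction. Here this converts each deep excursion into a long forecast.

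In Section \ref{S:joining}, we study limit distributions of the pair of orbits $(e^{k\ba}x,e^{k\bb}x)$. A martingale argument in the spirit of \cite{HS15} shows that the second coordinate follows the first along one root group. Section \ref{S:nondeg} supplies pairs of points which this root group shears apart. This produces unipotent invariance, and Ratner's theorem identifies the limit. The shearing goes back to Ratner, and its use with leafwise measures to \cite{EK03,Li06,EKL}. Resampling a common past is borrowed from \cite{BQ}. Section \ref{S:proofs} completes the proofs.

\section{Preliminaries}\label{S:pre}

\subsection{Plaque partitions and entropy}
A \textsl{root} is a pair $\alpha=(i,j)$ of distinct indices. We write $\alpha(\bff)=f_i-f_j$, $U_\alpha=\{I+tE_{ij}:t\in\RR\}$, and $u_\alpha=u_{ij}$ for the entry of a matrix $u$. Let $U(\bff)$ be the group generated by the $U_\alpha$ with $\alpha(\bff)>0$. A root that is positive on $\bff$ is \textsl{indecomposable} if it is not the sum of two such roots. Every $\bff\neq0$ has exactly two indecomposable roots, and the corresponding entries are homomorphisms $U(\bff)\to\RR$. \textsl{Duality} is the map $x\mapsto x^*$ to the dual lattice. It replaces $e^{\bff}$ by $e^{-\bff}$ and $u$ by its inverse transpose.

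Let $T$ be an invertible ergodic transformation of a standard probability space $(\Omega,m)$, with finite entropy $h(T)$. For a measurable partition $\eta$, put $\eta_k=T^{-k}\eta$. We call $\eta$ \textsl{increasing} if $\eta_1$ refines $\eta$. We discard invariant null sets without comment.

Suppose now that $\Omega$ is $X$ or $X\times X$, that $T$ is a diagonal translation, and that $U$ is its expanding horospherical group. A \textsl{plaque partition} is an increasing partition whose atoms have the form $V_\omega\omega$, where $V_\omega$ is a neighborhood of the identity in $U$ contained in a fixed bounded set. By recurrence, $U$ acts freely on almost every orbit.

\begin{lemma}\label{L:plaque}
Plaque partitions exist, and each of them satisfies $H(\eta_1|\eta)=h(T)$.
\end{lemma}
\begin{proof}
With atoms that are bounded but not uniformly so, both assertions are in \cite[\S9]{MT} and \cite[\S7]{EL10}. Take such a partition, and choose a base point measurably in each atom. Cut the atoms by a right translate of a fixed tiling of $U$ by bounded fundamental domains of a lattice, with piecewise smooth boundary. Call the result $Q$. On average over the translate, the points within $\epsilon$ of a cut have measure $O(\epsilon)$. By the Borel--Cantelli lemma, for a suitable translate the atoms of $\bigvee_{k\geq0}T^kQ$ still contain neighborhoods.
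\end{proof}

For a countable partition $R$ of finite entropy, write $R_k^n=\bigvee_{k\leq j\leq n}T^{-j}R$, and let $\cR$ be the invariant $\sigma$-algebra it generates.

\begin{lemma}\label{L:entropy}
Let $\eta$ be increasing with $H(\eta_1|\eta)=h(T)$. Then
$$H(R_0^n|\eta)=H(R_0^n)-o(n)\qquad\text{and}\qquad H(\eta_1|\eta\vee\cR)=h(T)-h(T,R).$$
\end{lemma}
\begin{proof}
By the chain rule and martingale convergence,
\begin{align*}
nh(T)=H(\eta_n|\eta)&\leq H(R_0^n|\eta)+\sum_{0\leq k<n}H(\eta_1|\eta\vee R_{-k}^{n-k})\\
&=H(R_0^n|\eta)+nH(\eta_1|\eta\vee\cR)+o(n).
\end{align*}
If $Q$ is a finite partition coarser than $\eta_1$, then $\bigvee_{k\geq1}T^kQ$ is coarser than $\eta$, so $H(Q|\eta\vee\cR)\leq h(T|\cR)$. By the Abramov--Rokhlin formula, this gives $H(\eta_1|\eta\vee\cR)\leq h(T)-h(T,R)$. Also $H(R_0^n|\eta)\leq H(R_0^n)=nh(T,R)+o(n)$. The displayed inequality forces both bounds to be sharp.
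\end{proof}

\subsection{Leaf systems and forecasts}

\begin{definition}
A \textsl{leaf system over $\bb\in\fa$} consists of $(\Omega,m,T)$ as above, an increasing partition $\eta$, and a measurable map $y:\Omega\to X$ with $y\circ T=e^{\bb}y$, such that
$$y(\omega')=u(\omega,\omega')\,y(\omega)\qquad\text{for }\omega'\in\eta(\omega),$$
where $u(\omega,\omega')$ lies in a fixed bounded subset of $U(\bb)$. It is \textsl{full} if $H(\eta_1|\eta)=h(T)$.
\end{definition}

We regard $u$ as a random matrix, by drawing $\omega$ and $\omega'$ conditionally independently given $\eta$. In this subsection, we fix a root $\beta$ with $\lambda=\beta(\bb)>0$ and put $r=u_\beta$. We assume that $r$ is not almost surely zero, and that $r(\omega,\omega'')=r(\omega,\omega')+r(\omega',\omega'')$ on each atom.

\begin{definition}
A \textsl{forecast} on an integer interval $[k,k+\ell)$ is a measurable set $Y$ such that $|r(T^k\omega,T^k\omega')|\leq e^{-\lambda\ell}$ whenever $\omega,\omega'\in Y$ lie in the same atom of $\eta_k$.
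\end{definition}

\begin{lemma}\label{L:forecast}
\begin{enumerate}
\item[(i)] For every $\epsilon>0$ there are $c,D_0>0$ and sets $G_N$ with the following properties. Almost every point lies in $G_N$ for all large $N$. If $N$ is large and $Y_1,\dots,Y_p$ are forecasts on disjoint subintervals of $[-N,N]$, each of length at least $D_0$ and of total length at least $\epsilon N$, then
$$m(G_N\cap Y_1\cap\dots\cap Y_p)\leq e^{-cN}.$$
\item[(ii)] One has $r\neq0$ almost surely.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\rho>0$, let $E$ be the set of $\omega$ for which the conditional law of $r(\omega,\cdot)$ gives mass at most $1-\rho$ to each interval of length $\rho$. It is $\eta$-measurable, and we choose $\rho$ so that $m(E)>0$. Choose $L\geq1$ with $(1+2\sup|r|)e^{-\lambda L}\leq\rho$.

Let $Y$ be a forecast on $[k,k+\ell)$. Call $j$ a \textsl{test time} if $k\leq j\leq k+\ell-L$, and put $Y^{(j)}=\{m(Y|\eta_{j+L})>0\}$. This set contains $Y$ up to a null set. Two of its points in one atom of $\eta_j$ satisfy $|r(T^j\omega,T^j\omega')|\leq\rho$. Hence
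$$m(Y^{(j)}|\eta_j)\leq1-\rho1_E\circ T^j.$$
Now let $j$ run over the test times of $Y_1,\dots,Y_p$ in one residue class modulo $L$. Successive conditioning shows that $\prod_j1_{Y^{(j)}}(1-\rho1_E\circ T^j)^{-1}$ has integral at most $1$. Summing over the classes, we get
\begin{equation}\label{E:tests}
m\Big\{\omega\in\bigcap_iY_i:T^j\omega\in E\text{ for at least }M\text{ test times }j\Big\}\leq L(1-\rho)^{M/L}.
\end{equation}

Let $G'$ be the set of points that visit $E$ with frequency at least $m(E)/2$ in every interval of length at least $D_0$ containing $0$. Take $D_0\geq4L/m(E)$ so large that $m(G')>1-\epsilon/8$. Let $G_N$ consist of the points that are outside $G'$ at no more than $\epsilon N/2$ times in $[-N,N]$. For a point of $G_N$, the given intervals containing a visit to $G'$ have total length at least $\epsilon N/2$. So \eqref{E:tests} applies with $M=\epsilon Nm(E)/8$. This proves (i).

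If (ii) fails, the conditional law of $r$ has point masses on a set of positive measure. In each such atom of $\eta$, select the points corresponding to the leftmost of the heaviest point masses. They form a set of positive measure that is a forecast on $[0,N)$ for every $N$. This contradicts (i).
\end{proof}

\subsection{Leafwise measures and Ratner's theorem}\label{SS:leafwise}
Let $V\cong\RR$ be a root group acting on the second factor of $X\times X$, and let $m=\int\delta_z\times\nu_z\,d\mu(z)$ be a probability measure. Its leafwise measures $m^V_\omega$ are Radon measures on $\RR$, defined up to scalars and measurable in $\omega$. We use the following facts from \cite[\S6]{EL10}.
\begin{itemize}
\item[(L1)] There is a conull set such that, if $\omega$ and $v\omega$ both belong to it with $v\in V$, then $m_\omega^V$ is the translate of $m^V_{v\omega}$ by $v$.
\item[(L2)] Almost everywhere, $m^V_{(z,y)}$ is the leafwise measure of $\nu_z$ at $y$. Leafwise measures are equivariant under translations normalizing $V$.
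\item[(L3)] Almost everywhere, $m_\omega^V([-n,n])$ grows at most polynomially in $n$.
\item[(L4)] The measure $m$ is $V$-invariant if and only if almost every $m_\omega^V$ is Lebesgue measure.
\end{itemize}

\begin{lemma}\label{L:Ratner}
Let $\bb$ have no zero entry. The only probability measure on $X$ invariant under $e^{\bb}$ and under a root group $V$ is $m_X$.
\end{lemma}
\begin{proof}
By Ratner's theorem \cite{Ra91}, each $V$-ergodic component is the invariant measure on a closed orbit $Lg\Gamma$ of a connected group $L\supseteq V$. Suppose that $L\neq G$. By Borel density, $g^{-1}Vg$ lies in a proper connected $\QQ$-subgroup $H$ of $\SL_3$. If $H$ were irreducible on $\QQ^3$, it would be a torus or a form of $\mathrm{SO}_3$, and neither contains a transvection. So $H$ preserves a rational line or plane. It follows that $g\ZZ^3$ or its dual has a nonzero $V$-fixed vector, which lies in a coordinate plane.

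It remains to see that lattices $x$ meeting a given coordinate plane $P$ nontrivially form a null set; the dual case is the same. On this invariant set, consider the covolume of $x\cap P$ in its span. Along an orbit it equals $\|e^{k\bb}\zeta\|$ for a nonzero $\zeta$ in $\RR^3$ or $\bigwedge^2\RR^3$. Neither space has a zero weight, so the covolume tends to infinity in at least one time direction. Poincar\'e recurrence finishes the proof.
\end{proof}

\section{The Non-degeneracy Estimate}\label{S:nondeg}

In this section, we prove the following proposition. It will be applied both to $\mu$ and to the limit measures.

\begin{proposition}\label{P:nondeg}
Let $\bb$ have no zero entry, and consider a full leaf system over $\bb$ in which $u$ is not almost surely the identity. Then for each of the two indecomposable roots $\beta$ of $\bb$, the entry $u_\beta$ is not almost surely zero.
\end{proposition}

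\begin{lemma}\label{L:row}
Let $\bb$ have no zero entry, with $b_3<\min\{b_1,b_2\}$, and let $\{i,j\}=\{1,2\}$. Suppose that in a full leaf system over $\bb$, the matrix $u-I$ almost surely vanishes outside its $j$-th row. Then $u_{j3}=0$ almost surely.
\end{lemma}
\begin{proof}
Suppose not. Then Lemma \ref{L:forecast} applies to $r=u_{j3}$. Put $\chi=\min\{b_1,b_2\}-b_3$ and $y_n=y\circ T^n$. Fix a Borel section $\sg:X\to G$ that is bounded on compact sets, and define $\gamma_n(\omega)\in\Gamma$ by
$$e^{n\bb}\sg(y)=\sg(y_n)\gamma_n.$$
Let $l(\omega)$ be the line spanned by $\sg(y)^{-1}\be_3$, and let $p(\omega)$ be the projective class of the $i$-th row of $\sg(y)$. Then $l\subset\ker p$ and $p\circ T^n=p\gamma_n^{-1}$. For a compact set $K\subset X$ we have two observations, with constants depending on $K$.
\begin{itemize}
\item[(a)] If $y,y_n\in K$, then $\gamma_n$ determines $l$ up to $O(e^{-\chi n})$. Indeed, $e^{nb_3}\gamma_n^{-1}$ is within $O(e^{-\chi n})$ of a rank one matrix of norm $\asymp1$ with image $l$.
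\item[(b)] If $\omega'\in\eta(\omega)$ and $y,y'\in K$, then $\sg(y')=u\sg(y)\delta^{-1}$ with $\delta$ in a fixed finite subset of $\Gamma$. Here primes denote values at $\omega'$. We have $p'=p\delta^{-1}$. The line $\delta^{-1}l'$ is spanned by $\sg(y)^{-1}(\be_3-r\be_j)$, so it lies in $\ker p$, at distance $\asymp|r|$ from $l$.
\end{itemize}

\medskip
\textsl{Step 1: the law of $p$ has dimension zero.}
Divide the dual projective plane into a grid of $O(e^{\chi n})$ cells of size $\asymp e^{-\chi n/2}$, and let $P_n$ be the cell containing $p$. We claim that
\begin{equation}\label{E:dimzero}
H(P_n)=o(n).
\end{equation}
Fix $\epsilon>0$, and choose $K$ so that $y\in K$ with probability at least $1-\epsilon$. By (b),
$$H(P_n|\eta)\leq\epsilon\chi n+O(1).$$

Partition $\{y\in K\}$ according to the first return time $t$ of $y$ to $K$ and the value of $\gamma_t$. Add $\{y\notin K\}$ as one more atom, and call this partition $R$. Given $t$, there are $e^{O(t)}$ possible values of $\gamma_t$, so $H(R)<\infty$ by Kac's lemma. The name $W=R_0^n(\omega)$ determines $\gamma_n$ when $y,y_n\in K$. Let $W'$ be the name of $\omega'$. By conditional independence and Lemma \ref{L:entropy}, the mutual information satisfies
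$$I(\eta;W,W')\leq2\big(H(W)-H(W|\eta)\big)=o(n).$$

By Lemma \ref{L:forecast}(ii), there is $\rho>0$ such that, with probability at least $1-5\epsilon$, we have $y,y',y_n,y'_n\in K$ and $|r|\geq\rho$. On this event, (a) and (b) show that $W,W',\delta$ determine $p$ up to $O(e^{-\chi n})$. Hence $H(P_n|W,W')\leq5\epsilon\chi n+O(1)$. Therefore
$$H(P_n)\leq H(P_n|W,W')+I(\eta;W,W')+H(P_n|\eta)\leq6\epsilon\chi n+o(n),$$
and \eqref{E:dimzero} follows.

\medskip
\textsl{Step 2: a lattice vector near the coordinate plane.}
From now on, fix $K$ with $m(y\in K)\geq0.99$. Let $C$ denote constants depending only on $\bb$. Fix a small $\vartheta>0$ and put $k=\lfloor\vartheta n\rfloor$. We claim that for large $n$, with probability at least $0.9$, the lattice $y$ has a nonzero vector $\bv$ with
\begin{equation}\label{E:vector}
\|\bv\|\leq e^{Ck},\qquad|v_i|\leq e^{-\chi n/8}.
\end{equation}

By (b), the set $\{y\in K\}$ splits into boundedly many measurable parts, such that $\delta=I$ for any two points of the same part in the same atom. By (a), each set $\{y,y_k\in K,\ \gamma_k=\gamma\}$ is therefore a union of boundedly many forecasts on an interval $[0,\ell)$ with $k\ll\ell\leq k$. By Lemma \ref{L:forecast}(i), its intersection with $G_k$ has measure $O(e^{-ck})$.

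Suppose the claim fails for some large $n$. By \eqref{E:dimzero}, there is a set of measure $e^{-o(n)}$ inside $G_k\cap\{y,y_k\in K\}$ on which \eqref{E:vector} has no solution and both $P_n$ and $P_n\circ T^k$ are constant. On this set, $\gamma_k$ takes at least $e^{ck/2}$ values $\gamma$. Fix one of its points, with $\gamma_k=\gamma_*$ and with $p$ represented by a unit row vector $p_*$. The matrices $M=\gamma^{-1}\gamma_*$ form a set $\Sigma\subset\Gamma$ with $|\Sigma|\geq e^{ck/2}$, and
$$\|M\|\leq e^{Ck},\qquad p_*M=t_Mp_*+O(e^{Ck-\chi n/2})\quad\text{for some }t_M\in\RR.$$

We now find a nonzero integer matrix $B$ with
\begin{equation}\label{E:B}
\|B\|\leq e^{Ck},\qquad\|p_*B\|\leq e^{Ck-\chi n/4}.
\end{equation}
If two elements $M,M'\in\Sigma$ do not commute, take $B=MM'-M'M$. Suppose that $\Sigma$ is commutative. If one element had irreducible characteristic polynomial, then $\Sigma$ would consist of units of a cubic field. By Northcott's theorem, the logarithms of these units form a lattice whose shortest vector is bounded below by an absolute constant. This would give $|\Sigma|=O(k^2)$, which is false. So any $M\in\Sigma\smallsetminus\{I\}$ has a rational eigenvalue, and its minimal polynomial factors as $f_1f_2$ over $\ZZ$ with $f_1(M),f_2(M)\neq0$. We have $|f_1(t_M)f_2(t_M)|\leq e^{Ck-\chi n/2}$. So one of $f_1(M),f_2(M)$ satisfies \eqref{E:B}.

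For small $\vartheta$, the image under $\sg(y)$ of a nonzero column of $B$ solves \eqref{E:vector}. This contradiction proves the claim.

\medskip
\textsl{Step 3: an excursion into the cusp.}
Put $b_{\max}=\max_s|b_s|$ and $b_{\min}=\min_s|b_s|>0$. Let $N=2\lfloor\vartheta'n\rfloor$ and $N'=\lceil3Nb_{\max}/b_{\min}\rceil$. We first choose $\vartheta'$ small, and then $\vartheta$ much smaller. For large $n$, there is a point at which $y_{N/2},y_{N'},y_{-N'}\in K$, and at which $y$ has nonzero vectors $\bv,\bv'$ such that $\bv$ and $e^{N\bb}\bv'$ satisfy \eqref{E:vector}.

Suppose that $\bv$ and $\bv'$ are parallel. The primitive vector $\bv_0$ on their line has $\|\bv_0\|,\|e^{N\bb}\bv_0\|\leq e^{Ck}$. Considering each coordinate separately, we get
$$\|e^{N\bb/2}\bv_0\|\ll e^{Ck-Nb_{\min}/2}\to0.$$
This contradicts $y_{N/2}\in K$.

Otherwise $\bv\wedge\bv'\neq0$. Its two coordinates involving the index $i$ are at most $e^{2Nb_{\max}-\chi n/8}$. The third is at most $e^{2Nb_{\max}}$, and has weight $-b_i\neq0$. So for one choice of sign, $\|e^{\pm N'\bb}(\bv\wedge\bv')\|\to0$. This contradicts $y_{\pm N'}\in K$.
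\end{proof}

\begin{proof}[Proof of Proposition \ref{P:nondeg}]
The dual form of Lemma \ref{L:row} reads as follows: if $b_s$ is the strictly largest entry, and $u-I$ vanishes outside a column $j\neq s$, then $u_{sj}=0$.

After a permutation and possibly duality, we may assume that $b_1\geq b_2>b_3$ and $\beta=(2,3)$. Suppose that $u_{23}=0$ almost surely. Then $u-I$ vanishes outside the first row, so $u_{13}=0$ by Lemma \ref{L:row}. If $b_1=b_2$, this already gives $u=I$. If $b_1>b_2$, then $u-I$ vanishes outside the second column, and the dual form gives $u=I$. Both contradict the hypothesis.
\end{proof}

\section{The Non-divergence Estimate}\label{S:nondiv}

\subsection{Normalization}\label{SS:normal}
The hypotheses and the conclusion of Theorem \ref{T:dyn} are preserved by permuting coordinates, by duality, by replacing $\ba$ with $-\ba$, and by multiplying $\bb$ by a positive number. We claim that these operations bring any linearly independent pair to the form
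\begin{equation}\label{E:normal}
a_1\geq a_2>a_3,\qquad\bb=\bb_\theta:=\ba+\theta(-2,1,1),\qquad\theta>0.
\end{equation}
Write $q_{ij}=(b_i-b_j)/(a_i-a_j)$. Up to scaling $\bb$, the condition on $\bb$ says that $q_{23}>\max\{q_{13},0\}$.

Suppose that $a_1>a_2>a_3$. Then $q_{13}$ lies strictly between $q_{12}$ and $q_{23}$. Duality followed by reversal of the coordinates exchanges $q_{12}$ and $q_{23}$. Replacing $\ba$ by $-\ba$ and reversing the coordinates sends $(q_{12},q_{23})$ to $(-q_{23},-q_{12})$. So we can make $q_{23}$ positive and larger than $q_{12}$.

If $\ba$ has a repeated entry, we arrange that $a_1=a_2>a_3$. Exchanging the first two coordinates exchanges the distinct numbers $q_{13}$ and $q_{23}$. Duality together with $\ba\mapsto-\ba$ changes both signs. The claim follows.

In the rest of this section and in the next, we assume \eqref{E:normal}. Put $a=e^{\ba}$ and $\lambda=a_2-a_3$, and fix a plaque partition $\xi$ for $(X,\mu,a)$. It defines a full leaf system over $\ba$, in which $u$ is nontrivial because the entropy is positive. By Proposition \ref{P:nondeg}, Lemma \ref{L:forecast} applies to $r=u_{23}$.

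\subsection{Deep excursions give forecasts}

\begin{proposition}\label{P:tight}
For $\mu$-almost every $x$ and every $\theta>0$, the sequence of measures $\frac1N\sum_{0\leq k<N}\delta_{e^{k\bb_\theta}x}$ is tight.
\end{proposition}

We first fix some notation. Let $\lambda_1,\lambda_2$ denote the first two successive minima, and put
$$\Delta(x)=-\log\min\{\lambda_1(x),\lambda_1(x^*)\}.$$
This function is proper, and $|\Delta(e^{\bff}x)-\Delta(x)|\leq\max_i|f_i|$. Since $\lambda_1(x^*)\leq\lambda_1(x)\lambda_2(x)$, whichever of $x,x^*$ attains the minimum has $\lambda_2\geq1$. The ergodic theorem for the bounded function $\Delta\circ a-\Delta$, together with recurrence, gives
\begin{equation}\label{E:sublinear}
\Delta(e^{t\ba}x)=o(|t|)\qquad\text{for $\mu$-almost every }x.
\end{equation}
Define
$$\kappa(\bff)=\frac{f_2-f_3}{a_2-a_3}-\frac{f_1-f_3}{a_1-a_3},\qquad\bc=(1,-2,1),\qquad\bc'=(-1,-2,3).$$
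Then $\ker\kappa=\RR\ba$ and $\kappa(\bb_\theta)>0$, while $\kappa(\bc)$ and $\kappa(\bc')$ are negative.

Let $C_0$ be a large constant. For $\kappa(\bff)\geq0$ and $\ell\geq1$, define two subsets of $X$:
\begin{itemize}
\item $x\in Y_1(\bff,\ell)$ if $e^{\bff}x$ has $\lambda_2\geq C_0\lambda_1$, and its shortest vector $\bv$ satisfies $|v_1|,|v_2|\leq e^{-\ell/3}|v_3|$;
\item $x\in Y_2(\bff,\ell)$ if $(e^{\bff}x)^*$ has $\lambda_2\geq C_0\lambda_1$, and its shortest vector $\bv$ satisfies $|v_1|,|v_3|\leq e^{-\ell/3}|v_2|$.
\end{itemize}

\begin{lemma}\label{L:Y}
For large $\ell$, both sets are forecasts on
$$J(\bff,\ell)=\big[k,\,k+\lfloor\ell/(4\lambda)\rfloor\big),\qquad\text{where }k=\lceil(f_2-f_3)/\lambda\rceil.$$
\end{lemma}
\begin{proof}
Let $x,x'$ lie in one atom of $\xi_k$, with $a^kx'=ua^kx$. Then $e^{\bff}x'=\tilde ue^{\bff}x$, where $\tilde u_\alpha=e^{\alpha(\bff-k\ba)}u_\alpha$. Since $\kappa(\bff)\geq0$, we have $\alpha(\bff-k\ba)\leq0$ for every root positive on $\ba$. So $\tilde u$ is uniformly bounded, and $|\tilde u_{23}|\asymp|u_{23}|$. If $C_0$ is large and both points lie in $Y_1$ or both in $Y_2$, the shortest vectors correspond under $\tilde u$, up to sign.

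For $Y_1$, this gives $v_2'=v_2+\tilde u_{23}v_3$ and $v'_3=v_3$. For $Y_2$, it gives $v_3'=v_3-\tilde u_{23}v_2+O(|v_1|)$ and $|v'_2|\ll|v_2|$. In both cases $|u_{23}|\ll e^{-\ell/3}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:tight}]
Fix a compact interval $\Theta\subset(0,\infty)$, on which implied constants may depend. Let $x$ satisfy \eqref{E:sublinear}, and let $\bb=\bb_\theta$ with $\theta\in\Theta$. Let $D$ be large, and let $t$ be large in terms of $x$. We claim that if $\Delta(e^{t\bb}x)\geq D$, then
\begin{equation}\label{E:deep}
x\in Y_1(\bff,\ell)\cup Y_2(\bff,\ell),\qquad D\ll\ell\ll t,\qquad\|\bff-t\bb\|\ll\ell,
\end{equation}
for some integer $\ell$ and some $\bff\in\ZZ\ba+\ZZ\bc$ with $\kappa(\bff)\geq0$.

Consider the triangle of points $\bff=t\bb+s\bc+s'\bc'$ with $s,s'\geq0$ and $\kappa(\bff)\geq0$. Choose $\bff_0$ in it to maximize $\Delta(e^{\bff}x)-(s+s')/2$, and put $h=\Delta(e^{\bff_0}x)$. Then
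$$h\geq D+(s+s')/2,\qquad h\leq o(t)+O(\kappa(\bff_0)),$$
where the second bound comes from \eqref{E:sublinear}. Either $\kappa(\bff_0)\gg t$, or $s+s'\gg t$ and hence $h\gg t$. In both cases $h\ll\kappa(\bff_0)$. So there is an integer $\ell\asymp h$ with $\ell\leq h/12$ such that $\bff_0+\ell\bc$ and $\bff_0+\ell\bc'$ are still in the triangle.

Suppose that $e^{\bff_0}x$ has a vector of length $e^{-h}$, and apply $e^{\ell\bc'}$. Its image is the shortest vector, with $\lambda_2/\lambda_1\geq e^{h/2}$. By the maximality of $\bff_0$, it has length at least $e^{-h-\ell/2}$. Its first two coordinates are at most $e^{-h-\ell}$. If instead the dual lattice has a vector of length $e^{-h}$, we apply $e^{\ell\bc}$, and obtain the same for the first and third coordinates. Rounding to a nearby point of $\ZZ\ba+\ZZ\bc$ with $\kappa\geq0$ proves \eqref{E:deep}.

Now fix $\epsilon>0$. Suppose that $\Delta(e^{t\bb}x)\geq D$ for at least $2\epsilon N$ integers $0\leq t<N$, where $N$ is large. Apply \eqref{E:deep} to those with $t\geq\epsilon N$. Each such $t$ lies in a bounded dilate of its interval $J(\bff,\ell)$. By Vitali's covering lemma and Lemma \ref{L:Y}, the point $x$ belongs to a family of forecasts on disjoint subintervals of $[-CN,CN]$. Their lengths are $\gg D$, and their total length is $\gg\epsilon N$.

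We count the possible families, as $\theta$ ranges over $\Theta$. There are $O(N)$ ways to specify $\theta$ up to $1/N$, and $\exp O(ND^{-1}\log D)$ ways to choose the intervals. For an interval $J$, there are then $O(|J|^2)$ choices of $\bff$, $\ell$ and the type of the set. So there are at most $\exp O(ND^{-1}\log D)$ families.

By Lemma \ref{L:forecast}(i), the intersection of each family with $G_{CN}$ has measure at most $e^{-cN}$, where $c>0$ does not depend on $D$. Take $D$ large. By the Borel--Cantelli lemma, for almost every $x$ our supposition fails for all large $N$ and all $\theta\in\Theta$. Letting $\epsilon$ and $\Theta$ run through sequences finishes the proof.
\end{proof}

\section{The Limit Joinings}\label{S:joining}

\subsection{Adapted measures}
Write $\sn(r)=I+rE_{23}$. The conditional measure of $\mu$ on $\xi(z)$ is the image, under $u\mapsto uz$, of a probability measure $\sigma_z$ on a fixed bounded subset of $U(\ba)$. For a bounded function $F$ on $X\times X$, put
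$$\cK F(z,y)=\int F(uz,\sn(u_{23})y)\,d\sigma_z(u).$$
Let $b=e^{\bb_\theta}$ and $T=(a,b)$. We call a $T$-invariant probability measure $m$ on $X\times X$ \textsl{adapted} if its first marginal is $\mu$, and $\int\cK F\,dm=\int F\,dm$ for all $F\in C_c(X\times X)$. The identity then holds for all bounded Borel $F$.

\begin{proposition}\label{P:adapted}
For $\mu$-almost every $x$ and every $\theta>0$, each weak-$*$ limit point of $\frac1N\sum_{0\leq k<N}\delta_{(a^kx,b^kx)}$ is adapted.
\end{proposition}
\begin{proof}
By Proposition \ref{P:tight} and the ergodic theorem, each limit is a $T$-invariant probability measure with first marginal $\mu$.

Fix $F\in C_c(X\times X)$ and a compact interval $\Theta\subset(0,\infty)$, and put $F_k(x)=F(a^kx,b^kx)$. If $a^kx'=ua^kx$ with $u\in U(\ba)$, then $b^kx'=u^{(k)}b^kx$, where $u^{(k)}$ is obtained by multiplying $u_{12}$ and $u_{13}$ by $e^{-3\theta k}$. This has two consequences, uniformly in $\theta\in\Theta$. First,
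$$\mathbb{E}(F_k|\xi_k)(x)=\cK F(a^kx,b^kx)+o(1)\qquad\text{as }k\to\infty.$$
Second, given $\epsilon>0$, there is $L$ with $|F_k-\mathbb{E}(F_k|\xi_{k+L})|\leq\epsilon$ for all $k\geq0$.

In each residue class modulo $L$, the functions $\mathbb{E}(F_k|\xi_{k+L})-\mathbb{E}(F_k|\xi_k)$ are bounded martingale differences. By Azuma's inequality,
$$\mu\Big\{x:\Big|\frac1N\sum_{0\leq k<N}(F-\cK F)(a^kx,b^kx)\Big|>3\epsilon\Big\}\ll e^{-cN}.$$
Changing $\theta$ by at most $N^{-2}$ changes this average by $o(1)$. So a union bound over $O(N^2)$ values of $\theta$ shows that, for almost every $x$, the average tends to zero for all $\theta\in\Theta$.

By Lusin's theorem, there are compact sets $K_n$ with $\mu(K_n)\to1$ on which $z\mapsto\sigma_z$ is continuous. On $K_n\times X$, the function $\cK F$ agrees with a continuous function bounded by $\sup|F|$. Almost every $a$-orbit visits $K_n$ with frequency $\mu(K_n)$. Hence we may pass to the limit and obtain $\int(F-\cK F)\,dm=0$. Countably many $F$ and $\Theta$ suffice.
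\end{proof}

\subsection{Rigidity of adapted measures}

\begin{proposition}\label{P:rigid}
If $\bb=\bb_\theta$ has no zero entry, then the second marginal of every adapted measure is $m_X$.
\end{proposition}
\begin{proof}
Let $m=\int\delta_z\times\nu_z\,d\mu(z)$ be adapted. Since $u\mapsto u_{23}$ is a homomorphism on $U(\ba)$, the sets
$$\tilde\xi(z,y)=\{(uz,\sn(u_{23})y):uz\in\xi(z)\}$$
form a measurable partition. Since $m$ is adapted, $\cK$ is the conditional expectation with respect to $\tilde\xi$. The elements $a$ and $b$ both expand the $(2,3)$ entry by $e^\lambda$. So $\tilde\xi$ is increasing, and for each $\tau\in\ZZ$ the partition $\tilde\xi_\tau$ and its conditional measures are lifted from $\xi_\tau$ in the same way. In particular,
\begin{equation}\label{E:equivariance}
\nu_{uz}=\sn(u_{23})\nu_z\qquad\text{for almost every $z$ and almost every }uz\in\xi_\tau(z).
\end{equation}
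Backward ergodic averages of functions in $C_c(X\times X)$ have the same limit along each atom of $\tilde\xi$. So invariant sets are $\tilde\xi$-measurable, and almost every ergodic component of $m$ is adapted. We may therefore assume that $m$ is ergodic. Let $\nu$ be its second marginal.

The partition $\tilde\xi$ and the second projection define a leaf system over $\bb$, whose displacements are nontrivial and lie in the single group $U_{23}$. By Proposition \ref{P:nondeg}, it is not full. Since $H(\tilde\xi_1|\tilde\xi)=h_\mu(a)$, we conclude that
\begin{equation}\label{E:excess}
h(T)>h_\mu(a).
\end{equation}

\medskip
\textsl{Step 1: asymptotic pairs.}
We construct random points $\omega=(z,y)$ and $\omega'=(z',y')$, each with law $m$, and a sign $\varsigma\in\{\pm1\}$. They will satisfy
$$z'=u^0z\in\xi(z),\qquad y'=\sn(u^0_{23})\,g\,y,\qquad g\in U(-\varsigma\bb),$$
with $u^0=I$ when $\varsigma=1$. Moreover, with positive probability,
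\begin{equation}\label{E:transverse}
(g_{12},g_{31},g_{32})\neq(0,0,0).
\end{equation}
Recall that $b_2>b_3$.

Suppose first that $b_2\geq b_1\geq b_3$, and take $\varsigma=1$. Let $\eta$ be a plaque partition for $T^{-1}$, and let $\cZ$ be the $\sigma$-algebra of the first coordinate. Apply Lemma \ref{L:entropy} to $T^{-1}$ and a finite generator of $(X,\mu,a)$, which exists by Krieger's theorem. By \eqref{E:excess}, the conditional measures of $m$ given $\eta\vee\cZ$ are not almost all point masses. Draw $\omega,\omega'$ conditionally independently given $\eta\vee\cZ$. Then $z'=z$, and $g\neq I$ with positive probability. The off-diagonal entries of $g$ vanish outside the three positions in \eqref{E:transverse}, so \eqref{E:transverse} follows.

Suppose next that $b_1>b_2$ or $b_1<b_3$, and take $\varsigma=-1$. Let $\zeta$ be a plaque partition for $(X,\nu,b)$. Then $\eta=\xi\times\zeta$ is a plaque partition for $T$, so it gives a full leaf system over $\bb$. Its displacements are nontrivial, since otherwise $h(T)=H(\eta_1|\eta)\leq h_\mu(a)$. Draw $\omega,\omega'$ conditionally independently given $\eta$. The root $(1,2)$ is indecomposable if $b_1>b_2$, and the root $(3,1)$ is indecomposable if $b_1<b_3$. Left multiplication by $\sn(r)$ changes neither entry. So Proposition \ref{P:nondeg} gives \eqref{E:transverse}.

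\medskip
\textsl{Step 2: shearing.}
Let $j\to\varsigma\infty$. Then $g^{(j)}:=b^jgb^{-j}\to I$, and the distance between $T^j\omega$ and $T^j\omega'$ tends to zero uniformly. Write $(p_j,q_j,s_j)$ for the entries of $g^{(j)}$ in the positions of \eqref{E:transverse}. A computation gives
\begin{equation}\label{E:shear}
\sn(R)g^{(j)}\sn(-R)=g^{(j)}-Rp_jE_{13}+Rq_jE_{21}-R^2s_jE_{23}+Rs_j(E_{22}-E_{33}).
\end{equation}
The quantities $|p_j|$, $|q_j|$ and $|s_j|^{1/2}$ vary exponentially in $j$, with rates $b_1-b_2$, $b_3-b_1$ and $(b_3-b_2)/2$. These rates are distinct,because $b_1\neq0$.

Choose an event $\mathcal{E}$, of probability $10\epsilon>0$, on which \eqref{E:transverse} holds with a fixed pattern of zero entries and the nonzero entries are bounded away from zero. On $\mathcal{E}$, one fixed quantity among the three is $\asymp e^{-\chi|j|}$ for some $\chi>0$, and the others are $o(e^{-\chi|j|})$. Let $V$ be the corresponding group among $U_{13},U_{21},U_{23}$. It commutes with $U_{23}$.

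By Lemma \ref{L:forecast}(ii), there is $\rho>0$ with $\int\sigma_z\{|u_{23}|<\rho\}\,d\mu(z)<\epsilon$. Fix $0<\delta<1$, and choose an integer $\tau=\tau(j)$ with
$$e^{\lambda(j-\tau)}\asymp\delta e^{\chi|j|}.$$
For large $|j|$, we have $\xi_\tau(z)=\xi_\tau(z')$, since either $z=z'$ or $\tau\leq0$. Given the pair, draw $uz$ from the conditional measure of $\mu$ on this atom. Put $r=u_{23}$ and
$$\omega_*=(uz,\sn(r)y),\qquad\omega'_*=(uz,\sn(r)gy).$$
These points are drawn from the conditional measures on $\tilde\xi_\tau(\omega)$ and $\tilde\xi_\tau(\omega')$ respectively. So each has law $m$. The second coordinates of $T^j\omega_*$ and $T^j\omega'_*$ differ by the matrix \eqref{E:shear} with $R=e^{\lambda j}r$. By the invariance of $\mu$, with probability at least $1-\epsilon$,
\begin{equation}\label{E:size}
\rho\delta e^{\chi|j|}\ll|R|\ll\delta e^{\chi|j|}.
\end{equation}
When $\mathcal{E}$ and \eqref{E:size} hold, every limit point of \eqref{E:shear} is a nontrivial element of $V$, of size at most $C\delta$. Here $C$ does not depend on $\delta$.

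\medskip
\textsl{Step 3: invariance.}
Let $V$ act on the second coordinate. Since it commutes with $U_{23}$, (L2) and \eqref{E:equivariance} give, almost surely,
\begin{equation}\label{E:same}
m^V_{T^j\omega_*}=m^V_{T^j\omega},\qquad m^V_{T^j\omega'_*}=m^V_{T^j\omega'}.
\end{equation}
Let $Z_\delta$ be the set of points whose leafwise measure is proportional to its translate by some $t$ with $0<|t|\leq C\delta$. We claim that $m(Z_\delta)\geq\epsilon$.

Suppose not. By Lusin's theorem, there is a compact set $K$ with $m(K)>1-2\epsilon$ that is disjoint from $Z_\delta$, lies in the conull set of (L1), and on which the normalized leafwise measures are continuous. For every large $|j|$, with probability at least $10\epsilon-\epsilon-8\epsilon>0$, the event $\mathcal{E}$ occurs, \eqref{E:size} and \eqref{E:same} hold, and all four points in \eqref{E:same} lie in $K$. Choose such an outcome for each $j$, and pass to a subsequence. Then $T^j\omega_*\to\omega_\infty\in K$ and $T^j\omega'_*\to v\omega_\infty\in K$, where $v\in V$ is nontrivial of size at most $C\delta$. The points $T^j\omega$ and $T^j\omega'$ have a common limit in $K$. So \eqref{E:same} gives $m^V_{\omega_\infty}=m^V_{v\omega_\infty}$. By (L1), we get $\omega_\infty\in Z_\delta$, a contradiction.

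Let $\delta\to0$. On a set of measure at least $\epsilon$, the leafwise measure is proportional to arbitrarily small nontrivial translates of itself, and hence to all its translates. It therefore has the form $e^{ct}dt$, and $c=0$ by (L3). The set where the leafwise measure is Lebesgue is $T$-invariant, so it is conull. By (L4), $m$ is $V$-invariant, and so is $\nu$. Lemma \ref{L:Ratner} now gives $\nu=m_X$.
\end{proof}

\section{Proofs of Theorems \ref{T:main} and \ref{T:dyn}}\label{S:proofs}

\begin{proof}[Proof of Theorem \ref{T:dyn}]
Section \ref{SS:normal} uses only finitely many symmetries of $(\ba,\mu)$, so it suffices to treat the family \eqref{E:normal}. By Propositions \ref{P:adapted} and \ref{P:rigid}, almost every $x$ has the following property: whenever $\bb_\theta$ has no zero entry, the sequence $(e^{k\bb_\theta}x)_{k\geq0}$ equidistributes with respect to $m_X$. Apply this to the function $y\mapsto\int_0^1\phi(e^{t\bb_\theta}y)\,dt$.
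\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
The vectors $(w_1,w_2,-1)$ have no zero entry, and distinct weights give linearly independent vectors. Since $\mu$ is ergodic for the flow, almost every ergodic component of $\mu$ for $g_1^{\bw}$ has the same positive entropy. Apply Theorem \ref{T:dyn} to each of them.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:rigid}]
Let $E$ be the set of points whose forward trajectory under $e^{t\bb}$ equidistributes with respect to $m_X$. Then $\mu(E)=1$ by Theorem \ref{T:dyn}. If a probability measure $\nu$ is invariant under this flow, the ergodic theorem gives $\nu|_E=\nu(E)m_X$. The measures $\mu$ and $m_X$ are both $e^{\ba}$-ergodic, so they are equal or mutually singular. In the second case, $\mu$ is singular to $\nu$.
\end{proof}

\end{document}
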